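# Exponential growth of homology torsion in regular towers of hyperbolic 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every finite-volume hyperbolic 3-manifold has a cofinal tower of regular finite covers in which the torsion of the first integral homology grows exponentially with the degree. More generally, a compact orientable irreducible 3-manifold with empty or toroidal boundary has such a tower if and only if it has a hyperbolic piece. In particular, the torsion in abelianizations can grow exponentially along a residual chain of a finitely presented group. We also give an explicit group with four generators and three relators, and a residual chain in it, whose torsion growth rate is exactly the value $\log(2/\sqrt3)$ predicted by its $L^2$-torsion.

## 1. Introduction

For a finitely generated group $K$, let $\operatorname{tor}(K)$ be the order of the torsion subgroup of $K^{ab}$. A *residual chain* in a group is a descending sequence of finite-index normal subgroups with trivial intersection. It is *cofinal* if every finite-index subgroup contains one of its terms.

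Let $M$ be a compact, connected, orientable, irreducible 3-manifold with empty or toroidal boundary. Let $\operatorname{vol}(M)$ be the total volume of its hyperbolic pieces. Lê [Le2] proved that every residual chain $(\Gamma_i)$ in $\Gamma=\pi_1M$ satisfies
$$\limsup_{i\to\infty}\frac{\log\operatorname{tor}(\Gamma_i)}{[\Gamma:\Gamma_i]}\le\frac{\operatorname{vol}(M)}{6\pi}.$$
Conjectures of Bergeron–Venkatesh [BV], Lê [Le2] and Lück [Lü2] predict equality for suitable chains. However, the left side was not known to be positive in any example, even with $\Gamma$ an arbitrary finitely presented group. The existence of a finitely presented group with exponential torsion growth along a residual chain is Question 1 of Nikolov [Ni]. It is recorded as open in [AF] and [Ru].

The best previous results each give up part of the problem.

- Exponential growth occurs in abelian towers, where it is governed by Mahler measure [SW, Ra, Le1]. Liu [Li2] proved that if $\operatorname{vol}(M)>0$, then the relevant logarithmic Mahler measure is positive in some finite cover; see also Hadari [Ha]. The resulting chains have nontrivial intersection.
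- Liu [Li1] and Ascari–Fruchter [AF] obtained exponential growth along chains with trivial intersection whose terms are not normal. Non-normal chains can also have no torsion at all [Gu].
- Exponential growth is known with strongly acyclic coefficients [BV], in degrees at least two [AOS], and for groups that are not finitely presented [KKN].
- Nikolov [Ni] obtained arbitrarily fast growth in finitely presented pro-$p$ groups, along chains not known to have trivial intersection.

We prove the following.

**Theorem A.** *Let $M$ be as above, with $\operatorname{vol}(M)>0$. There are $c>0$ and a cofinal residual chain $(\Gamma_i)$ of characteristic subgroups of $\Gamma=\pi_1M$ such that*
$$\log\operatorname{tor}(\Gamma_i)\ge c\,[\Gamma:\Gamma_i]\qquad\text{for all } i.$$

With Lê's bound, this shows that such a chain exists if and only if $\operatorname{vol}(M)>0$. Since the subgroups are characteristic, every lattice in $\operatorname{Isom}(\mathbb H^3)$ has a residual chain with exponential torsion growth. We do not obtain the conjectured value $\operatorname{vol}(M)/6\pi$, and we prove nothing about congruence towers.

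For the following group we do obtain the predicted value. The proof is elementary and already answers Nikolov's question. Throughout, put
$$\kappa=\tfrac12\log\tfrac43=\log(2/\sqrt3).$$

**Theorem B.** *The group $G=\langle a,x,y,s\mid [s,x],\,[s,y],\,[s,axaya]\rangle$ is residually finite and has a cofinal residual chain $(G_i)$ with*
$$\lim_{i\to\infty}\frac{\log\operatorname{tor}(G_i)}{[G:G_i]}=\kappa=-\rho^{(2)}(G).$$

Here $\rho^{(2)}$ is $L^2$-torsion, with the sign convention of [Lü1].

McMullen's conjecture, proved in [Li2, Ha], says that some lift of a pseudo-Anosov map has a homological eigenvalue outside the unit circle. Our proof gives a positive proportion of such eigenvalues.

**Corollary C.** *Let $f$ be an orientation-preserving pseudo-Anosov map of a compact connected orientable surface $S$. There are $\varepsilon>0$, a cofinal tower of regular finite covers $S_i\to S$, and lifts $f_i$ of $f$, such that at least $\varepsilon\deg(S_i\to S)$ eigenvalues of $f_i$ on $H_1(S_i;\mathbb C)$, counted with multiplicity, have modulus greater than $1+\varepsilon$.*

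**Method.** It suffices to find arbitrarily deep regular covers whose Reidemeister torsion has logarithmic Mahler measure linear in the degree (§3). The Mahler measure of a polynomial is at least that of any face. For fibered manifolds, faces can be read off from closed orbits, an idea we take from Fried [Fr], Hadari [Ha] and Liu [Li2].

We construct one fixed cover in which a face consists exactly of the orbits of a two-symbol horseshoe (§§4–5). In every deeper cover, the face polynomial is then a determinant of $1\pm u\pm v$, where $u,v$ generate a free group. For suitable covers this determinant has independent random phases. We compute its Mahler measure asymptotically by counting perfect matchings (§2).

**Results used.** Theorem A relies on the following published theorems; see also [AFW].

- **(I1)** If $\operatorname{vol}(M)>0$, then a finite cover of $M$ fibers over the circle [Ag, Wi, PW].
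- **(I2)** Finitely generated subgroups of a torsion-free lattice $G<\mathrm{PSL}_2(\mathbb C)$ are separable [Ag, Wi].
- **(I3)** For such $G$, any two planes in $\mathbb H^3$ at positive distance are separated by a lift of a closed immersed quasi-Fuchsian surface in $\mathbb H^3/G$ [KM], [CF, Theorem 1.1].
- **(I4)** If $G\le\pi_1M$ is the group of a JSJ piece, then every finite-index subgroup of $G$ contains the intersection of $G$ with a finite-index subgroup of $\pi_1M$ [WZ, AFW].

## 2. A determinant over the free group

Let $\Lambda$ be a free abelian group of finite rank. For $0\ne P\in\mathbb C\Lambda$, let $\mu(P)$ be the average of $\log|P|$ over the torus of unitary characters of $\Lambda$. This logarithmic Mahler measure is additive, so it extends to rational functions. It vanishes on $\pm\lambda$ for $\lambda\in\Lambda$, and on $1-\lambda$ for $\lambda\neq1$. It is unchanged by embeddings $\Lambda\to\Lambda'$.

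For a homomorphism $\omega:\Lambda\to\mathbb Q$, let $\operatorname{in}_\omega P$ be the sum of the terms of $P$ of least $\omega$-degree. Then
$$\mu(P)\ge\mu(\operatorname{in}_\omega P).\tag{1}$$
To see this, scale $\omega$ to be integral, apply Jensen's formula to $t\mapsto P(t^\omega z)$, and average over $z$. Taking $\omega$ generic shows that $\mu(P)\ge0$ when $P$ has integer coefficients.

**Lemma 2.1.** *Let $P\neq0$ be a polynomial of degree at most one in each of $z_1,\dots,z_r$. For $p>0$, its $L^p$-norm on the unit torus satisfies $\|P\|_p\le c_p^{\,r}e^{\mu(P)}$, where $c_p=\|1+z\|_p$. Moreover $c_p\to1$ as $p\to0$.*

*Proof.* By subharmonicity, $\|1+tz\|_p$ increases with $t\in[0,1]$. Hence $\|a+bz\|_p\le c_p\max(|a|,|b|)$, which is the case $r=1$. In general, write $z'=(z_2,\dots,z_r)$. Then
$$\|P\|_p^p\le c_p^p\int\exp\Big(\int\log|P|^p\,dz_1\Big)dz'\le c_p^p\exp\int\log\Big(\int|P|^p\,dz'\Big)dz_1 .$$
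The second step is Jensen's inequality in $z_1$, applied to $|P|^p/\int|P|^pdz'$. Now use induction on $r$. Finally, $c_p\to e^{\mu(1+z)}=1$. ∎

Let $K$ have finite index in a group $U$, and let $\alpha:K\to\Lambda$ be a homomorphism. For $\xi\in\mathbb ZU$, let $\det_\alpha\xi\in\mathbb Z\Lambda$ be the determinant of right multiplication by $\xi$ on the free module $\mathbb Z\Lambda\otimes_{\mathbb ZK}\mathbb ZU$.

**Proposition 2.2.** *Let $H\le U$ be free with basis $u,v$, and let $(K_i)$ be a residual chain in $U$. Let $\alpha_i:K_i\to\Lambda_i$ be homomorphisms such that $\ker\alpha_i$ is normal in $U$ and $(K_i\cap H)^{ab}\to\Lambda_i$ is injective. Then, for each choice of signs, $\det_{\alpha_i}(1\pm u\pm v)\neq0$ and*
$$\lim_{i\to\infty}\frac{\mu\big(\det_{\alpha_i}(1\pm u\pm v)\big)}{[U:K_i]}=\kappa .$$

*Proof.* Drop the index $i$, and put $H_K=K\cap H$ and $n=[H:H_K]$. As a right $H$-module, $\mathbb Z\Lambda\otimes_{\mathbb ZK}\mathbb ZU$ splits into $[U:K]/n$ summands, indexed by the double cosets $KxH$. Each is induced from the homomorphism $h\mapsto\alpha(xhx^{-1})$ on $H_K$, whose kernel is $[H_K,H_K]$. So each contributes the expected log-determinant of $1\pm u\pm v$ in the representation of $H$ induced from a Haar-random character of $H_K$.

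The group $H_K$ is the fundamental group of the Cayley graph of $H/H_K$. Independent uniform phases on the $2n$ edges of this graph define a Haar-random character, and they absorb the signs. The quotient in the proposition therefore equals $\mu(P)/n$, where
$$P(z)=\det A(z),\qquad A(z)=I+Z_u+Z_v .$$
Here $Z_u$ and $Z_v$ have distinct variables in the positions $(h,hu)$ and $(h,hv)$ respectively, for $h\in H/H_K$.

The matrix $A(z)$ is a weighted biadjacency matrix of a cubic bipartite multigraph $\mathcal B$ on $2n$ vertices. This graph is the quotient of the cubic tree by $H_K$, so its girth tends to infinity with $i$.

*The second moment.* Distinct perfect matchings of $\mathcal B$ contribute distinct monomials to $P$. So $\|P\|_2^2$ is the number of perfect matchings, as in the Godsil–Gutman estimator. By Voorhoeve's theorem [Vo] (see also [Sc]), a cubic bipartite multigraph on $2n$ vertices has at least $(4/3)^n$ perfect matchings. Thus $P\neq 0$ and
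$$\log\|P\|_2\ge\kappa n.\tag{2}$$

*The supremum.* Let $z$ lie on the unit torus. If the girth exceeds $2k$, the phases cancel along every closed walk of length $2k$. Hence $\frac1n\operatorname{tr}(AA^*)^k=\int x^{2k}d\nu$, where
$$d\nu=\frac{3\sqrt{8-x^2}}{2\pi(9-x^2)}\,dx\qquad(|x|\le\sqrt8)$$
is the spectral measure of the cubic tree [McK]. Its Stieltjes transform at $y=w^{-1}+2w$, for $0<|w|<1/\sqrt2$, is $w/(1-w^2)$. Integrating gives
$$\int\log|y-x|\,d\nu(x)=-\log|w|-\tfrac12\log|1-w^2|.$$
Letting $w\to \sqrt{-1/2}$, we find $\int\log|x|\,d\nu=\kappa$. This is the logarithm of the Fuglede–Kadison determinant of $1+u+v$, computed in [BA].

We have $\|A(z)\|\le3$. Approximate $\frac12\log(x^2+\eta)$ by even polynomials on $[-3,3]$, and then let $\eta\to0$. This gives
$$\log\|P\|_\infty\le(\kappa+o(1))\,n.\tag{3}$$

*Conclusion.* By (3), $\limsup\mu(P)/n\le\kappa$. For $0<p<2$, Lemma 2.1 gives
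$$\|P\|_2^2\le\|P\|_\infty^{2-p}\|P\|_p^p\le\|P\|_\infty^{2-p}\big(c_p^{2n}e^{\mu(P)}\big)^p .$$
With (2) and (3), this yields $\liminf\mu(P)/n\ge\kappa-2\log c_p$. Let $p\to0$. ∎

The next observation supplies the injectivity hypothesis. For a finitely generated group $\Gamma$, let $\Gamma(n)$ be the intersection of all subgroups of index at most $n$. These subgroups are characteristic, of finite index, and cofinal.

**Lemma 2.3.** *If a free subgroup $H$ is a retract of $\Gamma$, then $(\Gamma(n)\cap H)^{ab}$ injects into $\Gamma(n)^{ab}/\text{torsion}$.*

*Proof.* Every endomorphism of $\Gamma$ maps $\Gamma(n)$ into itself. So the retraction restricts to a retraction $\Gamma(n)\to\Gamma(n)\cap H$. The latter group has torsion-free abelianization. ∎

## 3. From Mahler measure to homology torsion

Let $X$ be a finite connected complex and let $\alpha:\pi_1X\to\Lambda$ be a homomorphism. Suppose the twisted chain complex over the fraction field of $\mathbb Z\Lambda$ is acyclic. Then the Reidemeister torsion $\tau(X,\alpha)$ is a nonzero rational function, defined up to $\pm\Lambda$ [Tu]. We normalize it so that the circle has torsion $(1-z)^{-1}$.

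Write $\tau(X)$ when $\alpha$ is the quotient map from $K=\pi_1X$ to $\Lambda=K^{ab}/\text{torsion}$. For this $\Lambda$, let $K[d]$ be the kernel of $K\to\Lambda\otimes\mathbb Z/d$. It is characteristic in $K$.

The following is a version of the results of [SW, Ra, Le1]. We need it for these particular subgroups, and factorial moduli allow a short proof.

**Proposition 3.1.** *Suppose $\dim X\le3$ and $\tau(X)$ is defined. As $d\to\infty$ through the factorials,*
$$\liminf\frac{\log\operatorname{tor}(K[d])}{[K:K[d]]}\ge\mu(\tau(X)).$$
*If $\dim X=2$, the limit exists and equals $\mu(\tau(X))$.*

*Proof.* Let $b\ge1$ be the rank of $\Lambda$, and let $C$ be the chain complex over $\mathbb Z\Lambda$. Write $\tau=\tau(X)$ as an alternating product of nonzero minors of the boundary matrices, and let $\Theta$ be the product of these minors. Call a character $\chi$ of $\Lambda\otimes\mathbb Z/d$ *good* if $\Theta(\chi)\ne0$, and *bad* otherwise. Both sets are Galois invariant. For good $\chi$, the complex $C\otimes\mathbb C_\chi$ is acyclic with torsion $\tau(\chi)$.

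**Step 1.** We claim that there are $O(d^{b-1})$ bad characters, and that
$$d^{-b}\sum_{\chi\text{ good}}\log|\tau(\chi)|\longrightarrow\mu(\tau).\tag{4}$$
Choose coordinates $(z_1,z')$ on $\Lambda$ in which the terms of $\Theta$ have distinct $z_1$-degrees. Up to a monomial, each divisor $P$ of $\Theta$ then has the form $a\prod_j(z_1-\rho_j(z'))$, with $a$ a nonzero integer. The roots are bounded for $z'$ on the unit torus.

Fix a tuple $z'$ of $d$-th roots of unity. Call a $d$-th root of unity $z_1$ *exceptional* if it lies within $1/d$ of a root of $\Theta(\cdot,z')$. There are $O(1)$ exceptional values, and they include the bad ones. This proves the first claim.

For bounded $\rho$, the function $\log\max(|z_1-\rho|,1/d)$ has supremum norm and total variation $O(\log d)$ on the circle. Comparing Riemann sums with integrals gives, uniformly in $z'$,
$$\frac1d\sum_{z_1\text{ not exceptional}}\log|P(z_1,z')|=\log|a|+\sum_j\log^+|\rho_j(z')|+o(1).$$

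At a good exceptional point, the value of $P$ is a nonzero algebraic integer. Its degree is at most Euler's $\varphi(d)$, and its conjugates are bounded independently of $d$. Its norm has absolute value at least one, so $\big|\log|P|\big|=O(\varphi(d))$ there. Along the factorials $\varphi(d)=o(d)$, so these points are negligible.

The function $\log|a|+\sum_j\log^+|\rho_j(z')|$ is continuous, with integral $\mu(P)$. Averaging over $z'$ proves (4).

**Step 2.** Let $R=\mathbb Z[\Lambda\otimes\mathbb Z/d]$, so that $H_1(C\otimes R)=K[d]^{ab}$. Let $J$ be the ideal of elements killed by all bad characters, and $I$ the ideal of elements killed by all good ones. Put $E=R/(I\oplus J)$.

If $e$ is the sum of the idempotents of the bad characters, then $d^be\in R$. Thus $E$ is killed by $d^b$. It is also a quotient of $R/J$, which is free abelian of rank $O(d^{b-1})$. Hence $\log|E|=o(d^b)$. By the long exact sequence, the maps
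$$H_j(C\otimes I)\oplus H_j(C\otimes J)\longrightarrow H_j(C\otimes R)\tag{5}$$
have kernel and cokernel of order $e^{o(d^b)}$.

The groups $H_j(C\otimes J)$ are finite. The torsion of a rationally acyclic complex of free abelian groups is the alternating product of the orders of its homology groups. Since $C$ has Euler characteristic zero, the torsion of $C\otimes J\otimes\mathbb C$ does not depend on the basis of $J\otimes\mathbb C$. Therefore
$$\frac{|H_1(C\otimes J)|\,|H_3(C\otimes J)|}{|H_0(C\otimes J)|\,|H_2(C\otimes J)|}=\prod_{\chi\text{ good}}|\tau(\chi)|.\tag{6}$$
The group $H_3(C\otimes J)$ is finite and torsion-free, so it is trivial. Now (4)–(6) give the lower bound.

Suppose $\dim X=2$. Then $H_2(C\otimes J)=0$ for the same reason. Also $|H_0(C\otimes J)|=e^{o(d^b)}$ by (5), since $H_0(C\otimes R)=\mathbb Z$.

The group $\partial(C_2\otimes I)$ has rank $O(d^{b-1})$. It is rationally spanned by the boundaries of the 2-cells multiplied by $d^be$, which are integer vectors of length $d^{O(1)}$. By Hadamard's inequality, it has index $e^{o(d^b)}$ in its saturation in $C_1\otimes R$. This index bounds the torsion of $H_1(C\otimes I)$. So (4)–(6) also give the upper bound. ∎

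**Proof of Theorem B.** Let $F$ be free on $a,x,y$, and let $B=\langle x,y,axaya\rangle$. The three generators of $B$ are independent in $F^{ab}$, so they form a free basis of $B$. Thus $G$ is the HNN extension of $F$ in which $s$ centralizes $B$, and its presentation complex $X$ is aspherical.

By M. Hall's theorem, $B$ is separable in $F$. So any nontrivial reduced word in $G$ stays reduced and nontrivial in the corresponding HNN extension of some finite quotient of $F$. That extension is virtually free. Hence $G$ is residually finite.

Put $u=ax$ and $v=axay$. Then $a,u,v$ is a basis of $F$, so killing $a$ and $s$ retracts $G$ onto the free group $H=\langle u,v\rangle$. The Fox matrix of the relators with respect to $x,y,a$ is triangular, with diagonal entries
$$s-1,\qquad s-1,\qquad (s-1)(1+u+v).$$
Let $K=G(n)$, with cover $X_K$ and maximal free abelian quotient $\alpha$. Then
$$\tau(X_K)=\det\nolimits_\alpha(s-1)^2\,\det\nolimits_\alpha(1+u+v).$$
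Since $s$ has infinite order in $G^{ab}$, the first factor is a product of nonzero binomials $1-\lambda$. Lemma 2.3 and Proposition 2.2 now give $\mu(\tau(X_K))/[G:K]\to\kappa$.

Choose inductively $n_i\ge i$ with $G(n_i)\le G_{i-1}$, and put $G_i=G(n_i)[d_i]$ for a sufficiently large factorial $d_i$. Proposition 3.1 gives the asserted limit.

Finally, $s-1$ and $1+u+v$ act injectively on $\ell^2G$, with Fuglede–Kadison determinants $1$ and $e^\kappa$. The same triangular matrix therefore shows that $G$ is $L^2$-acyclic and that $-\rho^{(2)}(G)=\kappa$. ∎

## 4. Isolating a Schottky subgroup

In this section $G<\mathrm{PSL}_2(\mathbb C)$ is a torsion-free lattice, and $\mathbb B=\mathbb H^3\cup S^2$.

Let $C<G$ be a closed orientable quasi-Fuchsian surface group. A *wall* with group $C$ is a boundary component $W$ of the 1-neighbourhood of the convex hull of the limit set of $C$. The group $C$ acts cocompactly on $W$. The closure $\overline W$ cuts $\mathbb B$ into two components, whose closures we call *half-spaces*. By (I3), every point of $S^2$ has arbitrarily small half-space neighbourhoods.

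Call $u_1,\dots,u_k\in G$ a *Schottky system* if there are $2k$ pairwise disjoint half-spaces $A_j^\pm$ such that $u_j$ maps the half-space opposite to $A_j^-$ onto $A_j^+$.

**Lemma 4.1.** *Let $g_1,\dots,g_k\in G$ be pairwise non-commuting loxodromics, and let $a_1,\dots,a_k\in G$. For all large $m$, the elements $g_j^ma_jg_j^m$ form a Schottky system.*

*Proof.* Loxodromics in a discrete group that share one fixed point share both. So the attracting and repelling points $g_j^\pm$ are all distinct. Also $a_jg_j^+\ne g_j^-$, since otherwise $a_j$ would interchange $g_j^\pm$ and have order two.

Choose disjoint half-space neighbourhoods $A_j^-$ of the points $g_j^-$, avoiding all the $g_i^+$. The image under $g_j^ma_jg_j^m$ of the half-space opposite to $A_j^-$ shrinks to $g_j^+$ as $m\to\infty$. ∎

Fix a Schottky system. Let $H$ be the group it generates, and choose $o\in\mathbb H^3$ outside all the $A_j^\pm$. Let $W_j$ be the wall bounding $A_j^+$, with group $C_j$, co-oriented into $A_j^+$. For a subgroup $U\geq H$, the *$U$-walls* are the translates $gW_j$ with $g\in U$ and $1\le j\le k$.

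By ping-pong, $H$ is free on the $u_j$, and the $H$-walls are disjoint and dual to the edges of its Cayley tree. In particular, $hW_j$ is the only $H$-wall separating $ho$ from $hu_jo$.

Choose compact neighbourhoods $O_j$ of $\overline W_j$ in $\mathbb B$ so thin that the sets
$$\hat A_j^+=A_j^+\cup O_j,\qquad \hat A_j^-=A_j^-\cup u_j^{-1}O_j$$
are pairwise disjoint and miss $o$. Put
$$Y_j=\{o,u_jo\}\ \cup\bigcup_{(i,\epsilon)\ne(j,+)}\hat A_i^\epsilon\ \cup\bigcup_{(i,\epsilon)\ne(j,-)}u_j\hat A_i^\epsilon .$$
This compact set is disjoint from $O_j$. By ping-pong, it contains $Ho$ and every $hO_i$ with $h\in H$ and $(h,i)\ne(1,j)$.

Since $\overline W_j$ and $Y_j$ are disjoint compact subsets of $\mathbb B$, the points of $W_j$ within a given hyperbolic distance of $Y_j$ form a bounded set. So for every $L$ there is $R(L)$ with the following property.

**(F)** *If a point of the $H$-wall dual to an edge $[h,h']$ lies within $L$ of another $H$-wall, then it lies within $R(L)$ of both $ho$ and $h'o$.*

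Put also $W_0=\{o\}$ and $C_0=1$.

**Lemma 4.2.** *For every $L$ there is a finite-index subgroup $U\le G$ containing $H$ such that, for $g\in U$ and $0\le i,j\le k$,*
$$d(W_i,gW_j)\le L\quad\Longrightarrow\quad g\in(U\cap C_i)\,H\,(U\cap C_j).$$

*Proof.* For $j\ge1$, the group $C_j$ acts properly discontinuously on the complement of its limit set in $\mathbb B$. So all but finitely many $c\in C_j$ satisfy
$$cY_j\subset O_j,\qquad d(Y_j,cY_j)>L,\tag{7}$$
where distances are measured between the parts lying in $\mathbb H^3$. By residual finiteness, choose a finite-index subgroup $C_j'\le C_j$ whose nontrivial elements all satisfy (7). Put $C'_0=1$ and $\Pi=\langle H,C_1',\dots,C_k'\rangle$.

Let $g\in\Pi$ satisfy $d(W_i,gW_j)\le L$. Write
$$g=c_0h_1c_1\cdots h_lc_l,\qquad h_a\in H,\quad c_a\in C'_{j_a},\quad j_0=i,\quad j_l=j,$$
with $l\ge1$ minimal. Suppose $l\ge2$. By minimality, $c_a\ne1$ for $0<a<l$, and $(h_a,j_a)\ne(1,j_{a-1})$ for $1\le a\le l$. Thus $h_lW_j\subset Y_{j_{l-1}}$, and for $2\le a<l$ we have
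$$h_ac_aY_{j_a}\subset h_aO_{j_a}\subset Y_{j_{a-1}}.$$
Hence $h_2c_2\cdots h_lW_j\subset Y_{j_1}$. Also $h_1^{-1}W_i\subset Y_{j_1}$. It follows that
$$d(W_i,gW_j)\ge d(Y_{j_1},c_1Y_{j_1})>L,$$
a contradiction. So $g\in C_i'HC_j'$.

By cocompactness, $\{g\in G: d(W_i,gW_j)\le L\}$ is a finite union of double cosets $C_i'bC_j'$. By (I2), some finite-index subgroup $U\ge\Pi$ omits all those representatives $b$ that are not in $\Pi$. This $U$ works. ∎

Now fix a homomorphism $\phi:G\to\mathbb Z$ and a nonempty finite set $\Sigma\subset\phi^{-1}(1)$. Call $g\in G$ *directed* if it is conjugate in $G$ to a nonempty product of elements of $\Sigma$.

**Proposition 4.3.** *There are a finite-index subgroup $U\le G$ containing $H$, a retraction $r:U\to H$ killing all parabolic elements, and a constant $D$, with the following properties.*

*(a) Every directed $g\in U$ either is conjugate in $U$ into $H$, or satisfies $\phi(g)>\phi(r(g))$.*

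*(b) If a cyclically reduced word in the $u_j^{\pm1}$ is directed, then each of its subwords $w$ satisfies $\phi(w)\ge-D$.*

*Proof.* **Constants.** Put $n=\max_j|\phi(u_j)|$ and $\ell=\max_{s\in\Sigma}d(o,so)$. Define, in order,
$$B=1+\max\{|\phi(x)|:x\in G,\ d(o,xo)\le R(n\ell)+\ell\},$$
$$T=2B+n,\qquad L=\max\big\{T\ell,\ 2R(T\ell),\ \max_jd(o,u_jo)\big\}.$$
Take $U$ from Lemma 4.2. Note that $B$ was fixed before $U$.

**The retraction.** Any two $U$-walls at distance at most $L$ form a $U$-translate of a pair of $H$-walls. So two $U$-walls are either disjoint, or equal with the same index $j$ and the same co-orientation. They form a locally finite family, dual to a tree $\mathcal T$ on which $U$ acts.

Along a path in $\mathcal T$, read $u_j^{\pm1}$ on crossing a translate of $W_j$, with the sign given by the co-orientation. Reading along the path from $o$ to $go$ defines a homomorphism $r:U\to H$, which kills vertex stabilizers. A parabolic element preserves a horoball missing all $U$-walls, so $r$ kills it.

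By Lemma 4.2 with $i=0$, every $U$-wall meeting the segment $[o,u_jo]$ is an $H$-wall. So $r(u_j)=u_j$, and the Cayley tree $\mathcal T_H$ of $H$ is a subtree of $\mathcal T$.

**Crossing times.** Let $g\in U$ be directed. If $g$ fixes a vertex of $\mathcal T$, then $\phi(g)>0=\phi(r(g))$. So assume that $g$ has an axis. Let the axis cross the walls $V_i$, $i\in\mathbb Z$, in order, with $gV_i=V_{i+p}$ and $p>0$. Let $s_i$ be the letter read at $V_i$. Then $r(g)$ is conjugate to $s_1\cdots s_p$.

Since $g$ is directed, there are $x_t\in G$, for $t\in\mathbb Z$, with
$$\phi(x_t)=t,\qquad x_{t+1}\in x_t\Sigma,\qquad x_{t+\phi(g)}=gx_t.$$
Joining the points $x_to$ by geodesics gives an $\ell$-Lipschitz path $\gamma:\mathbb R\to\mathbb H^3$ with $\gamma(t+\phi(g))=g\gamma(t)$. By the choice of $B$,
$$h\in G,\quad d(\gamma(t),ho)\le R(n\ell)\quad\Longrightarrow\quad|t-\phi(h)|\le B.\tag{8}$$

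The compact set $\gamma([0,\phi(g)])$ lies between two of the walls $V_i$. By equivariance, $\gamma$ passes from one side of each $V_i$ to the other, and it has a first time $t_i$ of meeting $V_i$. We have $t_i<t_{i+1}$ and $t_{i+p}=t_i+\phi(g)$. Put $\delta_i=t_{i+1}-t_i-\phi(s_i)$. Then
$$\phi(g)-\phi(r(g))=\delta_1+\dots+\delta_p.\tag{9}$$
Call $i$ *short* if $t_{i+1}-t_i\le n$, and *long* if $t_{i+1}-t_i>T$. If $i$ is not short, then $\delta_i>0$. If $i$ is long, then $\delta_i>2B$.

**Claim 1.** *If $V_a,\dots,V_{b+1}$ belong to a single $U$-translate of $\mathcal T_H$, then $\delta_a+\dots+\delta_b\ge-2B$.*

The vertices of this translate form a coset of $H$. Write the edge dual to $V_i$ as $[h_i,h_{i+1}]$, with $h_{i+1}=h_is_i$. Put $\beta_i=t_i-\phi(h_i)$, so that $\delta_i=\beta_{i+1}-\beta_i$.

If $i$ is short, then (F) and (8) give $|\beta_i|\le B$ and $|\beta_{i+1}|\le B$. So the sum from the first short index to the last one telescopes to at least $-2B$. The remaining terms are positive. This proves Claim 1.

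**Claim 2.** *Let $I$ be an interval containing no long index. There is $x\in U$ such that, for all $i\in I$, the walls $V_i,V_{i+1}$ belong to $x\mathcal T_H$, and $\gamma(t_i),\gamma(t_{i+1})$ lie within $R(T\ell)$ of $xHo$.*

For a single index $i$, this follows from Lemma 4.2 and (F). A point cannot lie within $R(T\ell)$ of two different sets $xHo$ with $x\in U$, by Lemma 4.2 applied to $W_0$ and $W_0$. So the cosets $xH$ obtained for consecutive indices agree. This proves Claim 2.

**Proof of (a).** Suppose there is a long index. Modulo $p$, the indices split into the long ones and at most equally many maximal intervals of other indices. Each long index contributes more than $2B$ to (9). By the two claims, each interval contributes at least $-2B$. Hence $\phi(g)>\phi(r(g))$.

If there is no long index, apply Claim 2 with $I=\mathbb Z$. The point $\gamma(t_p)=g\gamma(t_0)$ lies within $R(T\ell)$ of both $xHo$ and $gxHo$. So $gxH=xH$, that is, $g\in xHx^{-1}$.

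**Proof of (b).** Let $g=s_1\cdots s_p\in H$ be cyclically reduced and directed. Its axis lies in $\mathcal T_H$, so Claim 1 applies to every interval. The sum (9) is zero. Passing to the complementary interval in a period shows that $\delta_a+\dots+\delta_b\le2B$ for $1\le a\le b\le p$. Hence
$$\phi(s_a\cdots s_b)=t_{b+1}-t_a-(\delta_a+\dots+\delta_b)\ge-2B.$$
Take $D=2B$. ∎

## 5. A horseshoe as a face

### 5.1. Torsion of a mapping torus

We recall a standard formula; see [Fr], [Ji] and [Li2, §2].

Let $Y$ be a compact connected orientable aspherical 3-manifold fibered over the circle. Let $\phi$ be the fibered class and $f$ the first return map of a suspension flow. The fiber may be disconnected. Let $\alpha:\pi_1Y\to\Lambda$ be such that $\phi$ is pulled back from a homomorphism $\Lambda\to\mathbb Q$.

Let $T_j$ be the matrices over $\mathbb Z\Lambda$ of the return map on the twisted cellular chains of the fiber. Then
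$$\tau(Y,\alpha)=P/Q,\qquad P=\det(I-T_1),\quad Q=\det(I-T_0)\det(I-T_2).$$
Here $P\in\mathbb Z\Lambda$ is $1$ plus terms of positive $\phi$-degree. Model each component of the fiber with one vertex and at most one 2-cell. Then $Q$ is a product of binomials $1-\lambda$, with $\lambda$ of positive degree. In particular,
$$\mu(\tau(Y,\alpha))=\mu(P)\ge0.\tag{10}$$
The twisted Lefschetz formula gives, in the completion with respect to $\phi$-degree,
$$\frac PQ=\exp\sum_{m\ge1}\frac1m\sum_{\mathbf F}\operatorname{ind}(\mathbf F)\,\alpha(\gamma_{\mathbf F}).\tag{11}$$
The inner sum runs over the Nielsen fixed point classes of $f^m$, and $\gamma_{\mathbf F}$ is the closed orbit of duration $m$ through a point of $\mathbf F$.

### 5.2. Choosing the horseshoe

Let $N$ be a compact orientable fibered 3-manifold whose interior is hyperbolic of finite volume. Let $G=\pi_1N$, and let $\phi:G\to\mathbb Z$ be a primitive fibered class, with fiber $S$. By Thurston's classification, we may take the return map $f$ to be pseudo-Anosov, with dilatation $\theta>1$ [FLP].

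The group $G$ acts on $\tilde N=\tilde S\times\mathbb R$ by $g(x,t)=(gx,t+\phi(g))$, where $x\mapsto gx$ is a lift of $f^{-\phi(g)}$. Closed orbits are represented by the elements $g$ with $\phi(g)>0$ that fix a point of $\tilde S$.

If such a $g$ fixes an interior point, it fixes no other point. Indeed, the horizontal and vertical lengths of the flat geodesic between two fixed points would be preserved, and would also be multiplied by $\theta^{\pm\phi(g)}$.

Choose a compact set $\Delta\subset\tilde S$ whose $\ker\phi$-translates cover $\tilde S$. Define "directed" using the finite set
$$\Sigma=\{s\in\phi^{-1}(1):s\Delta\cap\Delta\ne\emptyset\}.$$
Then every element $g$ representing a closed orbit is directed. To see this, suppose $gx=x$. Choose $x_t\in\phi^{-1}(t)$ with $x\in x_t\Delta$ for $0\le t<\phi(g)$, and put $x_{\phi(g)}=gx_0$. Each $x_t^{-1}x_{t+1}$ lies in $\Sigma$, and their product is $x_0^{-1}gx_0$.

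Fix a nonsingular flat square $\mathcal R$ in the interior of $\tilde S$, with sides along the invariant foliations. Scale its coordinates to $[-3,3]^2$, with the first direction expanded by $f^{-1}$. Let $\mathcal P$ be the set of $g\in G$ with $\phi(g)>0$ that map some strip $I\times[-3,3]\subset\mathcal R$ onto a strip $[-3,3]\times I'\subset\mathcal R$. On this strip, $g$ is affine with derivative
$$\sigma(g)\operatorname{diag}\big(\theta^{\phi(g)},\theta^{-\phi(g)}\big),\qquad\sigma(g)=\pm1.$$

The set $\mathcal P$ is a semigroup, and $\sigma$ is multiplicative on it. Each $g\in\mathcal P$ has a fixed point in $\mathcal R$, of index $-\sigma(g)$, and this is its only fixed point. The centralizer of $g$ fixes that point, so it meets $\ker\phi$ trivially and is infinite cyclic. In particular, $g$ is loxodromic.

**Lemma 5.1.** *The semigroup $\mathcal P$ meets every coset of every finite-index normal subgroup $K$ of $G$.*

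*Proof.* Let $\mathcal R_0=(-1,1)^2$ and $x\in G$. The pseudo-Anosov suspension flow on the cover $N_K$ is transitive. So it has arbitrarily long orbit segments from the image of $\mathcal R_0\times\{0\}$ to the image of $x(\mathcal R_0\times\{0\})$. Lifting one gives $g\in Kx$ with $\theta^{\phi(g)}\ge2$, and a point $z\in\mathcal R_0$ with $gz\in\mathcal R_0$.

Since $4\theta^{-\phi(g)}\le2$, the affine map that agrees with $g$ near $z$ takes a full-height strip of $\mathcal R$ onto a full-width strip of $\mathcal R$. By continuation, it agrees with $g$ on that strip. So $g\in\mathcal P$. ∎

To obtain regular covers, we need a horseshoe whose group is a retract of a *normal* subgroup of finite index.

**Proposition 5.2.** *Let $\mathcal F$ be a cofinal family of finite-index normal subgroups of $G$. There are $G_0\in\mathcal F$ and a Schottky system $u,v\in\mathcal P\cap G_0$ such that $H=\langle u,v\rangle$ has the following properties.*

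*(i) There is a retraction $G_0\to H$ killing all parabolic elements.*

*(ii) Every directed element of $H$ is conjugate in $H$ to a positive word in $u,v$.*

*Proof.* The group $G$ has a nonabelian finite quotient. So, by Lemma 5.1, $\mathcal P$ contains three pairwise non-commuting elements. By Lemma 4.1, suitable powers of them form a Schottky system. Proposition 4.3 gives a finite-index subgroup $U_1$ retracting onto the free group they generate.

Compose this retraction with the map sending the three generators to $x_1,x_2,(x_1x_2)^{-1}$ in the free group $F=\langle x_1,x_2\rangle$. We obtain a homomorphism $q:U_1\to F$ that kills parabolics and satisfies $q(\mathcal P\cap U_1)=F$.

Choose $G_0\in\mathcal F$ inside the preimage of a subgroup of index seven in $F$. Then $q(G_0)$ is free of rank at least eight. We claim that
$$q(\mathcal P\cap G_0)=q(G_0).\tag{12}$$
The image $\mathcal I$ of $\mathcal P\cap U_1$ in $F\times(U_1/G_0)$ is a semigroup projecting onto $F$. So for each $\xi\in\mathcal I$ there is $\eta\in\mathcal I$ with $\xi\eta$ in the finite factor, and hence $\xi^{-1}\in\mathcal I$. Thus $\mathcal I$ is a subgroup, necessarily of finite index. Its preimage in $U_1$ has finite index and contains $\mathcal P\cap U_1$. By Lemma 5.1, that preimage is all of $U_1$. This proves (12).

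Choose $e_1,\dots,e_8\in\mathcal P\cap G_0$ mapping to part of a basis of $q(G_0)$. They freely generate a subgroup $E$, and $q$ yields a retraction $G_0\to E$ killing parabolics.

For large $m$, the elements $y_j=e_j^me_{j+4}e_j^m$, for $1\le j\le4$, form a Schottky system in $\mathcal P$. They generate a free factor of $E$. Let $D$ be the constant of Proposition 4.3(b) for this system. For large $m'$, the elements
$$u=y_1^{m'}y_3y_1^{m'},\qquad v=y_2^{m'}y_4y_2^{m'}$$
form a Schottky system in $\mathcal P$ with $\phi(u),\phi(v)>D$. They again generate a free factor of $E$, which proves (i).

A cyclically reduced word in $u,v$ remains cyclically reduced when written in the $y_j$. If it is directed, then by Proposition 4.3(b) it contains neither $u^{-1}$ nor $v^{-1}$. This proves (ii). ∎

### 5.3. The face polynomial

Fix $u,v,H$ as in Proposition 5.2, and let $r:U\to H$ be given by Proposition 4.3 for this system. Put
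$$\omega=\phi-\phi\circ r:U\to\mathbb Z,\qquad \xi=1-\sigma(u)u-\sigma(v)v\in\mathbb ZU.$$

**Proposition 5.3.** *Let $K\le U$ have finite index. Let $\alpha:K\to\Lambda$ be such that $\phi|_K$ and $\omega|_K$ are pulled back from homomorphisms $\Lambda\to\mathbb Q$. Then*
$$\mu(\tau(N_K,\alpha))\ge\mu(\det\nolimits_\alpha\xi).$$

*Proof.* By Proposition 4.3(a), $\omega\ge0$ on every closed orbit of $N_U$. If equality holds, then by Proposition 5.2(ii) the orbit is represented by a positive word in $u,v$. Conversely, every nonempty positive word lies in $\mathcal P$. So it represents exactly one closed orbit, on which $\omega=0$.

Applying $r$ shows that two positive words are conjugate in $U$ only if they are cyclic permutations of each other. If a positive word $w$ equals $g^j$ with $g\in U$, then $g$ and $r(g)$ are $j$-th roots of $w$ in its infinite cyclic centralizer. So $g=r(g)\in H$.

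Hence the primitive closed orbits of $N_U$ with $\omega=0$ correspond bijectively to the primitive cyclic positive words. The primitive orbits over them in $N_K$ correspond to the primitive directed cycles $c$ in the graph on $K\backslash U$ with edges $x\to xu$ and $x\to xv$. The $j$-th iterate of such an orbit has index $-\sigma(c)^j$, where $\sigma(c)$ is the product of the signs of the letters of $c$.

It follows that the series (11) for $N_K$ has no terms of negative $\omega$-degree, and that its part of $\omega$-degree zero is
$$\prod_c\exp\Big(-\sum_{j\ge1}\frac{(\sigma(c)\alpha(c))^j}{j}\Big)=\prod_c\big(1-\sigma(c)\alpha(c)\big)=\det\nolimits_\alpha\xi .$$
The last equality is the identity $\log\det(I-Z)=-\sum_j\operatorname{tr}(Z^j)/j$ for the weighted adjacency matrix of the graph.

Multiplying (11) by $Q$ gives $\operatorname{in}_\omega P=(\operatorname{in}_\omega Q)\det_\alpha\xi$. The polynomial $\operatorname{in}_\omega Q$ is a product of units and binomials $1-\lambda$, so $\mu(\operatorname{in}_\omega Q)=0$. Now apply (1) and (10). ∎

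## 6. Proofs of Theorem A and Corollary C

**Proof of Theorem A.** Passing to a characteristic finite cover changes only the constant $c$. So by (I1) we may assume that $M$ fibers. By the Nielsen–Thurston decomposition of the monodromy, the fibration restricts to each JSJ piece, and the fibered class is nonzero on each JSJ torus.

Let $N$ be a hyperbolic piece, possibly $M$ itself, and put $G=\pi_1N\le\Gamma$. The fibered class of $M$ restricts to a positive multiple of a primitive fibered class $\phi$ on $G$.

We use the following extension principle. *If $K\le\Gamma$ has finite index, then any homomorphism on $K\cap G$ that kills parabolics extends to $K$.* Indeed, $K$ is the fundamental group of a graph of groups in which $K\cap G$ is a vertex group with parabolic incident edge groups. Send all other vertex groups and all stable letters to $1$.

By (I4), the groups $G\cap\Gamma_0$, with $\Gamma_0$ characteristic of finite index in $\Gamma$, form a cofinal family in $G$. Apply Proposition 5.2 to this family. We obtain $G_0=G\cap\Gamma_0$ and $H=\langle u,v\rangle$. By the extension principle, $H$ is a retract of $\Gamma_0$. Let $U,r,\omega,\xi$ be as in §5.3. All of these are now fixed.

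Let $K=\Gamma_0(n)$, which is characteristic in $\Gamma$. Put $\Lambda=K^{ab}/\text{torsion}$ and $K'=K\cap G$, and let $\alpha:K'\to\Lambda$ be the natural map. By (I4), $K'\le U$ for large $n$, and these subgroups form a residual chain in $U$. The remaining hypotheses of Propositions 2.2 and 5.3 hold for the following reasons.

- The kernel of $\alpha$ is normal in $G$, since the kernel of $K\to\Lambda$ is normal in $\Gamma$.
- The map $(K'\cap H)^{ab}\to\Lambda$ is injective, by Lemma 2.3.
- A positive multiple of $\phi|_{K'}$ extends to $K$, and $\phi\circ r|_{K'}$ extends to $K$ by the extension principle. So $\phi$ and $\omega$ are pulled back from homomorphisms $\Lambda\to\mathbb Q$.

Therefore, as $n\to\infty$,
$$\mu(\tau(N_{K'},\alpha))\ge(\kappa-o(1))\,[U:K'].\tag{13}$$

Cut the cover $M_K$ along the preimages of the JSJ tori. The group of each such torus has nontrivial image in $\Lambda$, so the torus is acyclic with trivial torsion. By the gluing formula [Tu], $\tau(M_K)$ is the product of the torsions of the pieces, all taken with coefficients in $\Lambda$. By (10), every factor has $\mu\geq0$.

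There are $[\Gamma:K]/[G:K']$ pieces over $N$. The deck group permutes them transitively and acts on $\Lambda$ by automorphisms, so each of them satisfies (13). Thus
$$\liminf_{n\to\infty}\frac{\mu(\tau(M_K))}{[\Gamma:K]}\ge\frac{\kappa}{[G:U]}>0.\tag{14}$$

Fix $0<c<\kappa/[G:U]$. Given $\Gamma_{i-1}$, choose $n\ge i$ so large that $K=\Gamma_0(n)$ lies in $\Gamma_{i-1}$ and $\mu(\tau(M_K))>c\,[\Gamma:K]$. By Proposition 3.1, for a large factorial $d$, the subgroup $\Gamma_i=K[d]$ satisfies
$$\log\operatorname{tor}(\Gamma_i)\ge c\,[\Gamma:\Gamma_i].$$
The subgroups $\Gamma_i$, $i\ge1$, are characteristic, nested and cofinal. Since $\Gamma$ is residually finite, their intersection is trivial. ∎

**Proof of Corollary C.** Let $M$ be the mapping torus of $f$, with group $\Gamma$ and fibered class $\phi$. It is hyperbolic, by Thurston's theorem. By (14), there are $c>0$ and arbitrarily deep characteristic subgroups $K$ with $\mu(\tau)>c\,[\Gamma:K]$, where $\tau=\tau(M_K)$.

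The one-variable torsion $\tau(M_{K[d]},\phi)$ equals $\prod_\chi\tau(\chi t^\phi)$, where $\chi$ runs over the characters of $K/K[d]$. The Mahler measure of $t\mapsto\tau(\chi t^\phi)$ is continuous in $\chi$ on the unit torus, and its average is $\mu(\tau)$. So for large $d$,
$$\mu\big(\tau(M_{K[d]},\phi)\big)\ge c\,[\Gamma:K[d]].$$

Let $S'\to S$ correspond to $K[d]\cap\pi_1S$, let $f'$ be a lift of $f$, and put $e=[\mathbb Z:\phi(K[d])]$. Then $[\Gamma:K[d]]=e\deg(S'\to S)$. The monodromy of $M_{K[d]}$ differs from $(f')^e$ by a deck transformation, so the two agree after taking the same positive power. The left side above is therefore $e\sum\log^+|\rho|$, summed over the eigenvalues $\rho$ of $f'$ on $H_1(S';\mathbb C)$. Hence
$$\sum\log^+|\rho|\ge c\deg(S'\to S).$$

There are $O(\deg(S'\to S))$ eigenvalues, each of modulus at most the dilatation of $f$. This gives the required $\varepsilon$, independent of $S'$. Choosing the subgroups $K[d]$ to be nested and cofinal in $\Gamma=\pi_1S\rtimes\mathbb Z$ makes the covers $S'$ a cofinal tower. ∎
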